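\documentclass[11pt,reqno]{amsart}
\usepackage[margin=32mm]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\bA}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\n}{\mathsf n}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\ff}{\mathsf f}
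\newcommand{\yy}{\mathsf y}
\newcommand{\ep}{\epsilon}
\newcommand{\ox}{\otimes}
\newcommand{\nord}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Excited states and mass gap of the sine-Gordon model]{Baxter operators, excited states and the exact\\ mass gap of the quantum sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Baxter's $Q$-operator for the quantum sine-Gordon model on a circle, directly in the continuum, for all $\beta^2<4\pi$. We prove that the energy and momentum of every eigenstate are given by the asymptotics of a solution of Baxter's equation, normalized by hypergeometric integrals on an affine oper. We deduce that, as the circle grows, the spectral gap converges to the mass of the lightest breather predicted by Dashen, Hasslacher, Neveu and Zamolodchikov.
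\end{abstract}

\maketitle

\section{Introduction}
The \emph{quantum sine-Gordon model} on a circle of length $2\pi$ is defined by the Hamiltonian
\[ H=H_0-2\mu\int_0^{2\pi}\nord{\cos\beta\varphi(\sigma)}\,d\sigma . \]
Here $H_0$ is the Hamiltonian of a free massless periodic field $\varphi$ whose zero mode is taken modulo $2\pi/\beta$. For $\beta^2<4\pi$ normal ordering is the only renormalization needed \cite{Fr}.

This is the simplest affine Toda field theory. Vicedo \cite{V} showed that classically these theories are dihedral affine Gaudin models, and proposed that their quantum spectra should be described in the way Feigin and Frenkel \cite{FF} suggested for quantum KdV. Such applications to field theory motivate the work of Lacroix, Vicedo and Young \cite{LVY1,LVY2}. They conjectured that the eigenvalues of affine Gaudin Hamiltonians are hypergeometric integrals on affine opers, and checked this for the cubic Hamiltonians with at most one Bethe root. Quartic Hamiltonians were constructed in \cite{FY}. These results concern chiral algebras, which have no mass scale.

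For the massive Hamiltonian $H$ the expected answer goes back to \cite{BLZm,DdV,FRT}. Put
\[ g\coloneqq\frac{\beta^2}{8\pi},\qquad q\coloneqq e^{i\pi g},\qquad \xi\coloneqq\frac g{1-g},\qquad \rho\coloneqq\frac{1+\xi}2 . \]
Every eigenstate should carry a solution of \emph{Baxter's equation}
\begin{equation}\label{TQ}
T(x)Q(x)=Q(q^2x)+Q(q^{-2}x),
\end{equation}
whose asymptotics at $0$ and $\infty$ encode its energy and momentum. This is the quantum side of the massive ODE/IM correspondence \cite{LZ}. In large volume the gap should be the mass $2M\sin(\pi\xi/2)$ of the lightest breather \cite{DHN}, where according to \cite{Z}
\begin{equation}\label{M}
M=\frac{2\,\Gamma(\xi/2)}{\sqrt\pi\,\Gamma(\rho)}\left(\frac{\pi\mu\,\Gamma(1-g)}{\Gamma(g)}\right)^{\rho}.
\end{equation}
The derivations in these works are semiclassical, or use lattice models whose convergence to $H$ is not controlled, or assume the analytic properties of $Q$. Exact formulas have been proved at the free fermion point $\beta^2=4\pi$ \cite{BW,BMW}. Away from it we know of no proof for the excited levels or for the value of the gap.

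Here we prove both predictions for all $0<\beta^2<4\pi$. The first holds for a complete set of eigenstates and for every $\mu>0$. We do not prove the converse, that every solution of \eqref{TQ} with the right asymptotics comes from an eigenstate. Nor do we treat sectors with a twist or a topological charge.

\bigskip

The sections are arranged as follows.

In \S\ref{sec: vo} we show that integrated chiral vertex operators form a H\"older path of bounded operators, so that their ordered exponentials converge in norm. We then define $H$ and write its light-cone evolution as such an exponential.

In \S\ref{sec: Q} we construct the operators $\QQ(x)$ and $\TT(x)$ and prove their algebraic properties. We then state the main results, Theorems \ref{thm: main} and \ref{thm: gap}.

In \S\ref{sec: oper} we recall that the vacuum eigenvalues at $\mu=0$ are spectral determinants of a two-point affine oper. This fixes all the constants.

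In \S\ref{sec: asym} we prove Theorem \ref{thm: main}. The key fact is that $\QQ(x)$ is a compression of a unitary operator when $x$ lies on either of two rays. This gives sharp norm bounds, and an intertwining relation turns the bounds into asymptotic expansions.

Finally, in \S\ref{sec: gap} we take the large volume limit and prove Theorem \ref{thm: gap}.

Several ideas are borrowed. Ordered exponentials of vertex operators, and the operator $\TT(x)$, come from \cite{BLZ2,BLZm}; for their use along the light cone see \cite{RT}. Our $\QQ(x)$ is a continuum analogue of the operators of Baxter \cite{Bax} and of Pasquier and Gaudin \cite{PG}, and can be viewed as the B\"acklund defect of \cite{BCZ}. The relation \eqref{K} is of the kind obeyed by boundary reflection matrices \cite{DM}.

\section{Vertex operators and the Hamiltonian}\label{sec: vo}

\subsection{Fock spaces}
Fix $0<g<\frac12$, so that $\frac12<\rho<1$. We write $q^a=e^{i\pi ga}$. The letter $c$ denotes positive constants, and a star denotes the adjoint or the complex conjugate.

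For $n\in\ZZ$ let $\F_n$ be the Fock space, with vacuum $|n\rangle$, of the relations $[a_l,a_m]=l\delta_{l+m,0}$, $a_m^*=a_{-m}$. Let $\F$ be the Hilbert sum of the $\F_n$. It carries the \emph{charge} $\n$, the \emph{level} $\mathsf l\coloneqq\sum_{m>0}a_{-m}a_m$, and
\[ L_0\coloneqq g\n^2+\mathsf l,\qquad \sK\coloneqq q^{2\n},\qquad \sG\coloneqq q^{\n^2}. \]
Let $U$ be the shift $|n\rangle\mapsto|n+1\rangle$, commuting with the $a_m$. Let $C$ be the involution $|n\rangle\mapsto|{-n}\rangle$, $a_m\mapsto-a_m$. We write $O_{n'n}:\F_n\to\F_{n'}$ for the blocks of an operator $O$. A vector has \emph{finite energy} if it is a finite sum of eigenvectors of $L_0$.

For $\ep=\pm$ define $V_{\ep,m}=V_{-\ep,-m}^*$ by
\[ V_\ep[z]=\sum_{m\in\ZZ}V_{\ep,m}z^m\coloneqq U^\ep\exp\Big(\ep\sqrt{2g}\sum_{m>0}\frac{a_{-m}}mz^m\Big)\exp\Big(-\ep\sqrt{2g}\sum_{m>0}\frac{a_m}mz^{-m}\Big), \]
and put $V_\ep(u)\coloneqq\sum_me^{iuL_0}V_{\ep,m}e^{-iuL_0}$. As a boundary value from $\im u_1<\dots<\im u_r$,
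\begin{equation}\label{ope}
V_{\ep_1}(u_1)\cdots V_{\ep_r}(u_r)=\prod_{j<k}\Big(2i\sin\frac{u_j-u_k}2\Big)^{2g\ep_j\ep_k}\nord{V_{\ep_1}(u_1)\cdots V_{\ep_r}(u_r)}.
\end{equation}
The last factor is symmetric. Its $(n',n)$ block is the usual normal ordered exponential times $e^{ig(n+n')\sum\ep_ju_j}$.

Fix $g'\in(g,\frac12)$. For $m$ positive charges at $u_j$ and $m$ negative ones at $u'_j$, Cauchy's determinant formula gives the modulus of the prefactor in \eqref{ope} as
\begin{equation}\label{cauchy}
\Big|\det\Big(\frac1{2\sin\frac12(u_j-u_k')}\Big)\Big|^{2g}\le\Big(\sum_{\pi\in S_m}\prod_j\big|2\sin\tfrac12(u_j-u'_{\pi(j)})\big|^{-2g'}\Big)^{g/g'}.
\end{equation}
By Jensen's inequality, the integral of the right hand side over $[0,2\pi]^{2m}$ is at most $c^mm!^{g/g'}$. The right hand side only decreases when the points acquire imaginary parts. A non-neutral configuration can be completed by charges at non-real points, so the prefactor is always integrable.

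Write $V_\ep(f)\coloneqq\int_0^{2\pi}fV_\ep\,du$, $X_\ep[a,b]\coloneqq\int_a^bV_\ep\,du$ and $X_\ep\coloneqq X_\ep[0,2\pi]$. The next lemma refines the $L^2$ bound of \cite{CRW}.

\begin{lemma}\label{lem: V}
For all $v\in\F$, $m\in\ZZ$, $J\ge0$ and $0\le b-a\le2\pi$,
\[ \sum_{j=0}^J\|V_{\ep,m-j}v\|^2\le c(1+J)^{2g}\|v\|^2,\qquad \|X_\ep[a,b]\|\le c(b-a)^{1-g}. \]
Moreover, for either sign $\ep$, each subspace of fixed charge and positive level is spanned by vectors $V_{\ep,m}v$ with $m\ge1$.
\end{lemma}
\begin{proof}
Let $(1-z)^{2g-1}=\sum h_jz^j$, so that $h_j\ge c(1+j)^{-2g}$. Normal ordering gives
\[ (1-z'/z)^{2g-1}V_{-\ep}[z]V_\ep[z']+\tfrac z{z'}(1-z/z')^{2g-1}V_\ep[z']V_{-\ep}[z]=\textstyle\sum_m(z'/z)^m , \]
that is, $\sum_jh_j(V^*_{\ep,m-j}V_{\ep,m'-j}+V_{\ep,m'+1+j}V^*_{\ep,m+1+j})=\delta_{mm'}$. Contract this with the Fourier coefficients of $f$ and drop the second term, which is non-negative. We obtain
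\[ \sum_{j\ge0}h_j\|V_\ep(e^{iju}f)v\|^2\le2\pi\|f\|_{L^2}^2\|v\|^2. \]
This contains the first estimate. For the second we may assume $[a,b]=[0,\delta]$ with $\delta\le1$. Let $J=\lceil1/\delta\rceil$ and $k(u)=J^{-1}\sum_{0\le j<J}e^{iju}$, so that $\re k\ge\frac12$ on $[0,\delta]$. With $f=1_{[0,\delta]}/k$ we have $X_\ep[0,\delta]=J^{-1}\sum_{j<J}V_\ep(e^{iju}f)$. Hence $\|X_\ep[0,\delta]\|^2\le cJ^{2g-1}\delta\le c\delta^{2-2g}$.

A homogeneous vector $v$ orthogonal to the stated span is killed by $V_{-\ep,m}$ for all $m<0$. It is then fixed by the second exponential in $V_{-\ep}[z]$. Taking the logarithm gives $a_mv=0$ for all $m>0$, so $v$ has level zero.
\end{proof}

\subsection{Ordered exponentials}
Let $e=(e_+,e_-)$ be a pair of bounded operators on an auxiliary Hilbert space. Define
\[ \LL_{[a,b]}(e)\coloneqq\sum_{r\ge0}\ \sum_{\ep_1,\dots,\ep_r}e_{\ep_1}\cdots e_{\ep_r}\int_{b>u_1>\dots>u_r>a}V_{\ep_1}(u_1)\cdots V_{\ep_r}(u_r)\,du . \]
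We omit the interval when it is $[0,2\pi]$. Since $1-g>\frac12$, these are iterated Young integrals of the paths $X_\ep[a,u]$. The $r^{\rm th}$ term has norm at most $(c\|e\|(b-a)^{1-g})^r/r!^{1-g}$ by \cite[Theorem 2.2.1]{Ly}, so $\log\|\LL(e)\|\le c(1+\|e\|^{2\rho})$. Young integrals are limits of Riemann sums, so their matrix elements are the integrals of \eqref{ope}.

The operator $\LL_{[a,u]}(e)$ is the unique solution of $d\LL=\sum_\ep e_\ep\,dX_\ep\,\LL$ equal to $1$ at $u=a$, and the Leibniz rule holds. Its inverse is the oppositely ordered exponential of $-e$, and it is unitary if $e_-=-e_+^*$. By \eqref{ope},
\begin{equation}\label{exch}
V_\ep(u)V_{\ep'}(u')=q^{2\ep\ep'}V_{\ep'}(u')V_\ep(u),\qquad 0<u-u'<2\pi.
\end{equation}

\begin{lemma}\label{lem: fusion}
Suppose $e_\ep e'_{\ep'}=q^{2\ep\ep'}e'_{\ep'}e_\ep$ for all $\ep,\ep'$, and let $0\le u\le2\pi$. Then $\LL_{[0,u]}(e)$ commutes with $\LL_{[u,2\pi]}(e')$, and $\LL_{[0,u]}(e)\LL_{[0,u]}(e')=\LL_{[0,u]}(e+e')$.
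\end{lemma}
\begin{proof}
By \eqref{exch}, $e'_\ep X_\ep[u,u']$ commutes with $\LL_{[0,u]}(e)$ for $u\le u'\le2\pi$. This gives the first claim, and shows that the two sides of the second solve the same equation.
\end{proof}

\subsection{The Hamiltonian}
A bar denotes a second copy of all the objects above. The space of states is $\HH\coloneqq\bigoplus_n\F_n\ox\bar\F_n$. Let $\Pi$ be the projection of $\F\ox\bar\F$ onto $\HH$. Put $H_0\coloneqq L_0+\bar L_0$, $\sP\coloneqq L_0-\bar L_0$ and $\sC\coloneqq C\bar C$, and let $\sS$ exchange the two copies. The field $2\,\nord{\cos\beta\varphi}$ is
\[ \Phi(t,\sigma)\coloneqq\sum_\ep V_\ep(u)\bar V_\ep(\bar u),\qquad u=t+\sigma,\quad\bar u=t-\sigma. \]
On $\HH$ it is $2\pi$-periodic in $\sigma$. Let $W\coloneqq\int_0^{2\pi}\Phi(0,\sigma)d\sigma=2\pi\sum_{\ep,m}V_{\ep,m}\bar V_{\ep,m}$.

Suppose $v$ is an eigenvector of $\mathsf l$. For fixed $\ep$ the terms of $Wv$ are orthogonal, so by Lemma \ref{lem: V} the part of $Wv$ with $\mathsf l\le J$ has norm at most $c(1+J)^g\|v\|$. Hence $(1+\mathsf l)^{-a}W(1+\mathsf l)^{-b}$ is bounded for $a>g$ and $b>\frac12$. Taking adjoints and interpolating, it is bounded for some $a=b<\frac12$. So $W$ is form bounded by $H_0$ with relative bound zero, and we define
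\[ H\coloneqq H_0-\mu W \]
as a form sum. This is a self-adjoint holomorphic family with compact resolvent. Its eigenvalues and eigenvectors can therefore be chosen analytic in $\mu$ on the whole real line \cite[VII, \S\S3--4]{Kato}. It commutes with $\sP$, $\sC$ and $\sS$. From now on $\mu\ge0$.

\subsection{Light-cone evolution}
\begin{proposition}\label{prop: lc}
There is a unitary operator $\Omega$ on $\HH$, analytic in $\mu$ and commuting with $\sC$ and $\sS$, such that the operators $\sP_\pm\coloneqq\frac12\Omega(H\pm\sP)\Omega^{-1}$ obey
\[ e^{-i\tau\sP_+}=e^{-i\tau L_0}\Theta_\tau,\qquad\Theta_\tau\coloneqq\LL_{[0,\tau]}\big(\tfrac{i\mu}2\bar X_+,\tfrac{i\mu}2\bar X_-\big),\qquad0\le\tau\le2\pi. \]
\end{proposition}
\begin{proof}
For a bounded region $O$ of the cylinder let $S(O)$ be the time ordered exponential series of $i\mu\int_O\Phi\,dt\,d\sigma$. Take its matrix elements between vectors obtained from the vacuum by applying operators $X_\ep[a,b]$ and $\bar X_\ep[a,b]$. These span a dense subspace, by Lemma \ref{lem: V}. By \eqref{cauchy} the $r^{\rm th}$ term is at most $c^rr!^{g/g'-1}$, as in \cite{BR}. The same majorant works when $W$ is replaced by the bounded operator $e^{-\delta H_0}We^{-\delta H_0}$. The resulting Hamiltonians converge to $H$ in the norm resolvent sense as $\delta\to0$. By dominated convergence, $S(\{0<t<t_0\})=e^{it_0H_0}e^{-it_0H}$.

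By \eqref{exch}, two fields $\Phi$ commute when $u-u'$ and $\bar u-\bar u'$ have opposite signs and modulus less than $2\pi$. This has two consequences. First, $S(O'\cup O)=S(O')S(O)$, as an identity of integrands, if $O'$ lies above and $O$ below the graph of a $1$-Lipschitz function of $\sigma$. Second, on the regions
\[ R_\tau=\{0<u<\tau,\ 0<\bar u<2\pi\},\qquad\Delta=\{0<u<2\pi,\ -u<\bar u<0\} \]
we may order by $u$ instead of $t$. So $S(R_\tau)=\Theta_\tau$. Likewise $\Omega\coloneqq S(\Delta)$ is the ordered exponential of $\frac{i\mu}2\sum_\ep\bar X_\ep[-u,0]\,dX_\ep(u)$, which is norm convergent and unitary. It commutes with $\sC$, and with $\sS$ because $\Delta$ is symmetric under $\sigma\mapsto-\sigma$.

On the cylinder, $R_\tau\cup\Delta$ is also the union of the strip $\{0<t<\tau/2\}$ and the translate of $\Delta$ by $\tau$ in $u$. Therefore
\[ \Theta_\tau\Omega=e^{i\tau L_0}\Omega e^{-i\tau L_0}e^{i\tau H_0/2}e^{-i\tau H/2}=e^{i\tau L_0}\Omega e^{-i\tau(H+\sP)/2}.\qedhere \]
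\end{proof}

\section{Baxter operators}\label{sec: Q}

\subsection{A chiral intertwiner}
For $\lambda\in\CC$ let $\kappa\coloneqq\lambda/(q-q^{-1})$ and $D_I\coloneqq\LL_I(\kappa,\kappa)$. Define
\[ \sN\coloneqq\sG^{-1}D\sG^{-1}C,\qquad\sB_\ep(u)\coloneqq\sG^{-1}D_{[u,2\pi]}\sK^\ep D_{[0,u]}\sG^{-1}C. \]
These operators are unitary for real $\lambda$, and $D$ commutes with $C$.

\begin{lemma}
For $0\le u\le2\pi$,
\begin{equation}\label{loc}
\lambda\big[X_\ep[0,u],\sN\big]=\sB_\ep(u)-\sB_\ep(0).
\end{equation}
In particular,
\begin{equation}\label{K}
(\lambda X_\ep-\sK^\ep)\sN=\sN(\lambda X_\ep-\sK^{-\ep}).
\end{equation}
\end{lemma}
\begin{proof}
We have $[\sK^\ep,V_++V_-]=(q^2-1)(V_\ep\sK^\ep-\sK^\ep V_{-\ep})$. By \eqref{exch}, $V_\ep(u)\sK^\ep=q^{-1}\sG V_\ep(u)\sG^{-1}$ commutes with vertex operators at later points, and $\sK^\ep V_{-\ep}(u)=q^{-1}\sG^{-1}V_{-\ep}(u)\sG$ with those at earlier points. Hence
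\[ d\big(D_{[u,2\pi]}\sK^\ep D_{[0,u]}\big)=\lambda\big(\sG\,dX_\ep\,\sG^{-1}D-D\,\sG^{-1}dX_{-\ep}\,\sG\big), \]
which is \eqref{loc}. For \eqref{K}, note that $\sB_\ep(2\pi)=\sK^\ep\sN$ and $\sB_\ep(0)=\sN\sK^{-\ep}$.
\end{proof}

We shall also use the Coulomb gas operator
\begin{equation}\label{gas}
\sD(\eta)\coloneqq\sum_{r\ge0}\frac{\eta^r}{r!}\sum_{\ep_1,\dots,\ep_r}\int_{[0,2\pi]^r}\prod_{j<k}\Big|2\sin\frac{u_j-u_k}2\Big|^{2g\ep_j\ep_k}\nord{V_{\ep_1}(u_1)\cdots V_{\ep_r}(u_r)}\,du.
\end{equation}
Since $2\sum_{j<k}\ep_j\ep_k=(\sum\ep_j)^2-r$, it follows from \eqref{ope} that
\begin{equation}\label{DD}
\begin{gathered}
D_{n'n}=q^{(n'-n)^2/2}\sD(q^{-1/2}\kappa)_{n'n},\qquad(D^{-1})_{n'n}=q^{-(n'-n)^2/2}\sD(-q^{1/2}\kappa)_{n'n},\\
(\sD(\eta)_{n'n})^*=\sD(\eta^*)_{nn'}.
\end{gathered}
\end{equation}

\subsection{The operators $\QQ(x)$ and $\TT(x)$}
Let $s\coloneqq\mu^2\sin^2\pi g$. For $x\in\CC^\times$ we take the parameters of the two copies to be
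\[ \lambda=iq^{1/2}\sqrt{-x},\qquad\bar\lambda=\sqrt s/\lambda . \]
Let $D^\pm_I\coloneqq\LL_I(\kappa\bar\sK^{\pm1},\kappa\bar\sK^{\mp1})$, with auxiliary space $\bar\F$. Let $\sigma^\pm$ be the raising and lowering matrices on $\CC^2$, and let $k=\mathrm{diag}(q,q^{-1})$. Put $L\coloneqq\LL(\lambda\sigma^+,\lambda\sigma^-)$ and $\bar L\coloneqq\bar\LL(-\bar\lambda\sigma^-,-\bar\lambda\sigma^+)$. We define bounded operators on $\HH$ by
\[ \QQ(x)\coloneqq\Pi D^-\bar\sN^{-1}\sC,\qquad\TT(x)\coloneqq\tr_{\CC^2}\big(k^{-\n}L\bar L^{-1}k^{-\bar\n}\big). \]
In blocks, with $\eta=\sqrt{-x}/(2\sin\pi g)$ and $\bar\eta=\mu/(2\sqrt{-x})$,
\begin{equation}\label{blocks}
\begin{aligned}
\QQ_{n'n}&=q^{n^2-2nn'-n'^2}(DC)_{n'n}\ox(\bar D^{-1})_{n'n}=q^{2n(n-n')}\sN_{n'n}\ox(\bar D^{-1})_{n'n}\\
&=q^{n^2-n'^2}(\sD(\eta)C)_{n'n}\ox\bar\sD(\bar\eta)_{n'n}.
\end{aligned}
\end{equation}
Each term of $\QQ$ and $\TT$ contains an even number of vertex operators. So both are single valued and holomorphic in $x\in\CC^\times$, with norms at most $\exp c(|x|^\rho+|x|^{-\rho})$. By unitarity,
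\begin{equation}\label{unit}
\|\QQ(x)\|\le1\ \text{ if }\arg x=-\pi g,\qquad\|\TT(x)\|\le2\ \text{ if }\arg x=\pi(1-g).
\end{equation}
At $\mu=0$ we have $\QQ(x)=\bA(x)\ox1$, where $\bA(x)\coloneqq\bigoplus_n\sN_{nn}$ is entire in $x$.

\begin{proposition}\label{prop: alg}
The following hold for all $x,x'\in\CC^\times$.
\begin{itemize}
\item[$(i)$] $\QQ(x)^*=\QQ(x^*)$ and $[\sC,\QQ(x)]=0$. If $\mu>0$ then $\sS\QQ(x)\sS=\QQ(s/x)\sC$.
\item[$(ii)$] $\QQ(x)$ commutes with $\sP_+$ and $\sP_-$.
\item[$(iii)$] $\TT(x)\QQ(x)=\QQ(q^2x)+\QQ(q^{-2}x)$.
\item[$(iv)$] $[\QQ(x),\QQ(x')]=0$.
\end{itemize}
\end{proposition}
\begin{proof}
$(i)$ This is read off from the second line of \eqref{blocks}.

$(ii)$ Let $I=[0,\tau]$ and $I'=[\tau,2\pi]$. Since $i\mu/2=-\kappa\bar\lambda$, Lemma \ref{lem: fusion} shows that $\Theta_\tau D^-_I$ and $D_I^+\Theta_\tau$ are the ordered exponentials with $e_\ep=-\kappa(\bar\lambda\bar X_\ep-\bar\sK^{-\ep})$ and $e_\ep=-\kappa(\bar\lambda\bar X_\ep-\bar\sK^{\ep})$ respectively. By \eqref{K}, therefore, $\Theta_\tau D_I^-\bar\sN^{-1}=\bar\sN^{-1}D^+_I\Theta_\tau$. Also $\Theta_\tau$ commutes with $D^-_{I'}$, $\Pi$ and $\sC$. Hence
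\[ \Theta_\tau\QQ\,\Theta_\tau^{-1}=\Pi D^-_{I'}\bar\sN^{-1}D_I^+\sC . \]
On the other hand $e^{2\pi iL_0}=\sG^2$, so
\[ e^{i\tau L_0}\QQ\,e^{-i\tau L_0}=\Pi\,\sG^2D^-_I\sG^{-2}D^-_{I'}\bar\sN^{-1}\sC. \]
Compare the $(n',n)$ blocks, keeping the parts of $D_I$ and $D_{I'}$ of charges $m$ and $m'$, where $m+m'=n+n'$. Both are multiples of $D_{I'}D_IC\ox\bar\sN^{-1}\bar C$. The first multiple is $q^{-2nm-2n'm'}$. By \eqref{exch} the second is $q$ to the power
\[ -2n'(m+m')+2n'^2-2(n'-m)^2-2mm'=-2nm-2n'm' . \]
So $\QQ$ commutes with $e^{-i\tau\sP_+}$. For $\sP_-=\sS\sP_+\sS$ use $(i)$ when $\mu>0$; at $\mu=0$ it is clear.

$(iii)$ By Lemma \ref{lem: fusion},
\begin{align*}
\mathcal M&\coloneqq L\,\LL(\kappa k^{-1},\kappa k)=\LL(\kappa k^{-1}+\lambda\sigma^+,\ \kappa k+\lambda\sigma^-),\\
\bar{\mathcal M}&\coloneqq\bar\LL(\bar\kappa k^{-1},\bar\kappa k)\,\bar L=\bar\LL(\bar\kappa k^{-1}-\bar\lambda\sigma^-,\ \bar\kappa k-\bar\lambda\sigma^+).
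\end{align*}
Label the basis of $\CC^2$ by $\pm1$. In $(\TT\QQ)_{n''n}$, the term containing $L_{ab}\ox(\bar L^{-1})_{ba}$ has intermediate charge $n'=n''-(a-b)/2$. It equals $(\mathcal M_{ab}C)_{n''n}\ox((\bar{\mathcal M}^{-1})_{ba})_{n''n}$ times $q$ to the power
\[ -a(n''+n')+(n^2-2nn'-n'^2)+b(n'+n)+a(n'-n)=n^2-2nn''-n''^2 . \]
So the sum over $a,b$ is a trace. The four matrices defining $\mathcal M$ and $\bar{\mathcal M}$ preserve the line through $(1,1)$. They act on it by $q\kappa$ and $q^{-1}\bar\kappa$ respectively, and on the quotient by $q^{-1}\kappa$ and $q\bar\kappa$. These two contributions to the trace are $\QQ(q^{2}x)$ and $\QQ(q^{-2}x)$.

$(iv)$ Label the two sets of parameters by $1$ and $2$. Up to a phase depending only on $n$ and $n''$, the block $(\QQ_1\QQ_2)_{n''n}$ is
\begin{equation}\label{QQ}
\sum_{n'}q^{-2n'(n+n'')}(D_1)_{n'',-n'}(D_2)_{-n',n}\ox(\bar D_1^{-1})_{n''n'}(\bar D_2^{-1})_{n'n}.
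\end{equation}
Let $|z|=1$ and $z_j=zq^{2j+1}$. On the basis $b_j$ of $\ell^2(\ZZ)$ define
\begin{alignat*}{2}
e_+b_j&=(\kappa_1+\kappa_2z_j^{-1})b_{j+1},&\qquad e_-b_{j+1}&=(\kappa_1+\kappa_2z_j)b_j,\\
\bar e_-b_j&=(\bar\kappa_1+\bar\kappa_2z_j)b_{j+1},&\qquad\bar e_+b_{j+1}&=(\bar\kappa_1+\bar\kappa_2z_j^{-1})b_j.
\end{alignat*}
With $m=n''-n$, consider $\langle b_m,\LL(e)b_0\rangle\ox\langle b_0,\bar\LL(\bar e)^{-1}b_m\rangle$. Apply Lemma \ref{lem: fusion} to both factors. The term in which $D_2$ has charge $l$ and $\bar D_2^{-1}$ has charge $\bar l$ gets the weight $z^{-l-\bar l}q^{\bar l^2-l^2-2m\bar l}$. Setting $l=-n'-n$ and $\bar l=n'-n$, we see that \eqref{QQ} is the coefficient of $z^{2n}$, again up to a phase depending only on $n$ and $n''$.

Now $\kappa_1\bar\kappa_1=\kappa_2\bar\kappa_2$, so $\bar\kappa_1+\bar\kappa_2z_j^{\pm1}$ is $\kappa_1+\kappa_2z_j^{\mp1}$ times a factor symmetric in $1$ and $2$. The expression above is a sum over closed walks on $\ZZ$, and a closed walk crosses each edge equally often in each direction. The remaining factors therefore pair up into products $(\kappa_1+\kappa_2z_j)(\kappa_1+\kappa_2z_j^{-1})$, which are symmetric too.
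\end{proof}

\subsection{Main results}
Let $\Sigma\coloneqq\{x:|\arg(-x)|\le\pi(1-g)\}$. By an \emph{inner sector} we mean a set $\{|\arg(-x)|\le\phi\}$ with $\phi<\pi(1-g)$. Define
\[ \gamma\coloneqq\frac{2\pi}{\sin\pi\xi},\qquad w(x)\coloneqq\frac{\Gamma(\xi/2)\Gamma(1-\rho)}{\sqrt\pi}\big(-\Gamma(1-g)^2x\big)^\rho=\frac{\pi M}{2\cos(\pi\xi/2)}\Big(\frac{-x}{\sqrt s}\Big)^\rho, \]
with $M$ as in \eqref{M}. The function $w$ maps $\Sigma$ onto the closed right half-plane.

\begin{theorem}\label{thm: main}
Let $0<g<\frac12$ and $\mu>0$. The space $\HH$ has an orthonormal basis of joint eigenvectors of $H$, $\sP$, $\sC$ and all the operators $\Omega^{-1}\QQ(x)\Omega$ and $\Omega^{-1}\TT(x)\Omega$. On any such eigenvector, the eigenvalues $E$, $P$, $\varsigma$, $Q(x)$ and $T(x)$ have the following properties.
\begin{itemize}
\item[$(i)$] $Q$ and $T$ are holomorphic on $\CC^\times$, real on the real axis, and of order at most $\rho$ at $0$ and $\infty$. They obey \eqref{TQ}.
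\item[$(ii)$] As $x\to\infty$ in any inner sector,
\begin{align*}
Q(x)&=\sqrt g\,e^{w(x)}\Big(1-\frac\pi{\sin\pi\xi}\,\frac{E+P-\frac1{12}+o(1)}{w(x)}\Big),\\
\varsigma\,Q(s/x)&=\sqrt g\,e^{w(x)}\Big(1-\frac\pi{\sin\pi\xi}\,\frac{E-P-\frac1{12}+o(1)}{w(x)}\Big).
\end{align*}
\item[$(iii)$] All but finitely many zeros of $Q$ are positive and simple.
\end{itemize}
\end{theorem}

Thus every eigenvalue of $H$ comes from a solution of the Bethe equations $Q(q^2x_j)=-Q(q^{-2}x_j)$ for the zeros $x_j$ of $Q$.

\begin{theorem}\label{thm: gap}
Let $0<g<\frac12$, and let $\mathrm{gap}(\mu)$ be the distance from the lowest eigenvalue of $H$ to the rest of its spectrum. Then
\[ \lim_{\mu\to\infty}\frac{\mathrm{gap}(\mu)}M=2\sin\frac{\pi\xi}2 . \]
\end{theorem}

On a circle of length $R$ the Hamiltonian is $\frac{2\pi}RH$, with $\mu$ replaced by $\mu(R/2\pi)^{1/\rho}$. So Theorem \ref{thm: gap} says that, at fixed $\mu$, the gap tends to $2M\sin(\pi\xi/2)$ as $R\to\infty$.

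\section{Opers and vacuum eigenvalues}\label{sec: oper}
The material of this section is known. For $p\ge0$ consider the equation
\begin{equation}\label{ode}
\psi''(y)=\big(p^2+e^y-\varkappa xe^{gy}\big)\psi(y),\qquad\varkappa\coloneqq\Gamma(1-g)^2 .
\end{equation}
In the coordinate $z=e^{(1-g)y}/\varkappa x$, the form $(e^y-\varkappa xe^{gy})dy^2$ is a multiple of $\mathcal P(z)dz^2$ with $\mathcal P(z)=z^{\xi-2}(z-1)$. So \eqref{ode} is the two-point affine $\widehat{\mathfrak{sl}}_2$ oper of levels $\xi-2$ and $1$, as in \cite{FF} and \cite[\S6]{LVY2}.

Let $\psi$ be the solution asymptotic to $e^{py}/\Gamma(1+2p)$ as $y\to-\infty$. At $x=0$ it is the Bessel function $I_{2p}(2e^{y/2})$. The \emph{spectral determinant} is the locally uniform limit
\[ \A_p(x)\coloneqq\lim_{y\to+\infty}\psi(y)/I_{2p}(2e^{y/2}). \]
In the variable $e^{gy/2}$, \eqref{ode} is a radial anharmonic oscillator. We use two standard facts about it \cite{Vo,DT,BLZs}. First, $\A_p(x)=\prod_j(1-x/x_j)$, where $0<x_{1/2}<x_{3/2}<\dotsb$ and
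\begin{equation}\label{voros}
\frac1\pi\sum_l\arg(1-q^{-2}x_j/x_l)=j+2p .
\end{equation}
Second, uniformly as $x\to\infty$ in $\Sigma$,
\begin{equation}\label{wkb}
\A_p(x)=c_p(-x)^{-p/g}e^{w}\Big(1-\frac\gamma w\Big(\frac{p^2}g-\frac1{24}\Big)+O(w^{-2})\Big),\qquad c_0=\sqrt g,\quad c_p>0.
\end{equation}
This is the Liouville--Green expansion in its Bessel form \cite[Chapter 12]{Ol}. With $\mathcal U=e^y-\varkappa xe^{gy}$, the exponent $w$ and the term in $1/w$ are the analytically continued Beta integrals
\[ \int\mathcal U^{1/2}dy\qquad\text{and}\qquad\int\Big(\frac{p^2}{2\,\mathcal U^{1/2}}+\frac{\mathcal U''}{48\,\mathcal U^{3/2}}\Big)dy . \]
Up to normalization, the second is the hypergeometric integral $\int\mathcal P^{-1/2}v_1\,dz$ of \cite{LVY1}.

\begin{proposition}\label{prop: vac}
Let $\mathcal Z_{m',m}$ be the integral of $\prod_{j<k}|2\sin\frac12(u_j-u_k)|^{2g\ep_j\ep_k}$ over $m'$ positive and $m$ negative charges in $[0,2\pi]$. For every $d\ge0$,
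\[ \sum_{m\ge0}\frac{\eta^{2m}\mathcal Z_{m+d,m}}{(m+d)!\,m!}=\frac{\mathcal Z_{d,0}}{d!}\,\A_{gd/2}(x). \]
In particular $\langle0|\bA(x)|0\rangle=\A_0(x)$, and $\langle1|\bA(x)|1\rangle$ is a constant multiple of $x\A_g(x)$.
\end{proposition}
\begin{proof}
Let $p=gd/2$ and
\[ \pi_j(k)\coloneqq\frac{\Gamma(k+gj)\,\Gamma(k+gj+2p)}{\Gamma(k+gj+1-g)\,\Gamma(k+gj+1-g+2p)}. \]
By the expansion in Jack polynomials \cite[(2.3)--(2.7), (3.8)]{FLS}, the $m^{\rm th}$ term on the left is $\mathcal Z_{d,0}/d!$ times $(-\varkappa x)^md_m$, where $d_m=\sum_{0\le k_1\le\dots\le k_m}\prod_j\pi_j(k_j)$. On the other hand, the Frobenius series of $\psi$ is
\[ \psi=\sum_{m,k\ge0}\frac{(-\varkappa x)^md_{m,k}\,e^{(p+mg+k)y}}{\Gamma(1+mg+k)\Gamma(1+2p+mg+k)}. \]
Here $d_{0,k}=1$, and for $m\ge1$ we have $d_{m,-1}=0$ and $d_{m,k}=d_{m,k-1}+\pi_m(k)d_{m-1,k}$. Thus $d_{m,k}\to d_m$ as $k\to\infty$. By Laplace's method, the coefficient of $(-\varkappa x)^m$ in $\psi$ is asymptotic to $d_mI_{2p}(2e^{y/2})$.
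\end{proof}

\section{Asymptotics on all eigenstates}\label{sec: asym}

\subsection{A sharp norm bound}
\begin{lemma}\label{lem: norm}
For $x\in\Sigma$, every block of $\sN$ and of $\sB_\ep(u)$ has norm at most $|e^{w(x)}|$.
\end{lemma}
\begin{proof}
Up to phases and $C$, the blocks of $\sN$ are those of $\sD(\eta)$. On one boundary ray of $\Sigma$ the parameter $\lambda$ is real, so they are contractions. By the last relation in \eqref{DD}, they are contractions on the other ray as well.

Between fixed vectors of finite energy, the normal ordered product in \eqref{gas} is bounded by a polynomial in $r$. By Proposition \ref{prop: vac} and \eqref{wkb}, the matrix element of $\sD(\eta)$ is then $O(e^{(1+\delta)|w|})$ for every $\delta>0$. A holomorphic function on $\re w\ge0$ with this growth, and bounded by $1$ on the imaginary axis, is bounded by $|e^w|$ \cite[Theorem 6.2.4]{Boas}. We apply this to unit vectors.

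For $\sB_\ep(u)$, each $V_{\ep'}(u')$ with $u'<u$ acquires the phase $q^{2\ep\ep'}$. This affects none of the steps.
\end{proof}

Let $\EE(x)\coloneqq\sqrt g\,e^{w(x)}$, and define operators on $\F$ by
\[ \ff(x)\coloneqq\frac{\bA(x)}{\EE(x)},\qquad\yy_\ep(x)\coloneqq\frac1{i\lambda\EE(x)}\bigoplus_nq^{-2\ep n}\sN_{n+\ep,n}. \]
On $\Sigma$ we have $\|\ff\|=O(1)$ and $\|\yy_\ep\|=O(|x|^{-1/2})$. Now expand $\bar D^{-1}$ in \eqref{blocks} in powers of $\bar\kappa=\mu/(2i\lambda)$. The $r^{\rm th}$ term involves only blocks with $|n'-n|\le r$. So Lemma \ref{lem: norm} gives, in operator norm as $x\to\infty$ in $\Sigma$,
\begin{equation}\label{exp}
\frac{\QQ(x)}{\EE(x)}=\ff(x)-\frac\mu2\sum_\ep\yy_\ep(x)\bar X_\ep+O(1/x).
\end{equation}

By Proposition \ref{prop: alg} at $\mu=0$, $\ff$ commutes with $L_0$. Between vectors of finite energy,
\begin{equation}\label{Ly}
[L_0,\yy_\ep]=[\ff,V_\ep(0)].
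\end{equation}
Indeed, \eqref{K} gives $[X_\ep,\ff]=i(q^{4\ep n+2}-1)\yy_\ep$ on $\F_n$, while $i[L_0,X_\ep]=(q^{4\ep n+2}-1)V_\ep(0)$. This proves \eqref{Ly} for irrational $g$, and the matrix elements of both sides are continuous in $g$.

\subsection{Vectors of finite energy}
\begin{proposition}\label{prop: chiral}
Between vectors of finite energy, as $x\to\infty$ in $\Sigma$,
\[ \ff=1-\frac\gamma w\Big(L_0-\frac1{24}\Big)+O(1/x),\qquad\yy_\ep=-\frac\gamma wV_\ep(0)+O(1/x). \]
\end{proposition}
\begin{proof}
Write $\equiv$ for equality of such matrix elements up to $O(1/x)$. Let $f(u)=(2\sin\frac u2)^{2g}e^{i(2gn-m)u}$, which has bounded variation and vanishes at $0$ and $2\pi$. By \eqref{loc}, $\lambda[V_-(f),\sN]=-\int\sB_-\,df$, and the blocks of the right hand side are $O(\EE)$ by Lemma \ref{lem: norm}. Let $(1-z)^{2g}=\sum b_jz^j$. Then $V_-(f)$ equals $2\pi q^{-1}\sum b_jV_{-,m+j}$ on $\F_{n+1}$, and $2\pi q\sum b_jV_{-,m-j}$ on $\F_n$. The $(n,n)$ block therefore gives
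\begin{equation}\label{rec}
\sum_{j\ge0}b_j\big(V_{-,m+j}\,\yy_+-\yy_+V_{-,m-j}\big)\equiv0,\qquad m\in\ZZ.
\end{equation}
Each matrix element here is a finite sum. By normal ordering, $V_+(0)$ obeys the same relations exactly.

Let $\alpha\coloneqq\langle1|\yy_+|0\rangle$ and $\yy'\coloneqq\yy_+-\alpha V_+(0)$. The case $m=0$ of \eqref{rec} gives $\langle n+1|\yy'|n\rangle\equiv\langle n|\yy'|n-1\rangle$, so these are all $\equiv0$. For $m\ge1$, \eqref{rec} expresses $\langle v',\yy'V_{-,m}v\rangle$ through matrix elements of $\yy'$ with a smaller sum of levels. For $m\le-1$ it does the same for $\langle V_{+,-m}v',\yy'v\rangle$. By Lemma \ref{lem: V} and induction, $\yy'\equiv0$. Conjugating by $C$, we get $\yy_\ep\equiv\alpha V_\ep(0)$ for both signs.

Now \eqref{Ly} gives $[\ff-\alpha L_0,V_{+,m}]\equiv0$ for all $m$. Using $V_{+,0}|n\rangle=|n+1\rangle$ and Lemma \ref{lem: V} again, we find $\ff\equiv\A_0/\EE+\alpha L_0$. Evaluate this on $|1\rangle$ by Proposition \ref{prop: vac} and \eqref{wkb}. The unknown constant is fixed by $\alpha\to0$, and then $\alpha\equiv-\gamma/w$.
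\end{proof}

\subsection{Leading order}
The operators $\QQ(x)$ are normal, commute with each other and with $\sC$, and preserve the finite-dimensional joint eigenspaces of $\sP_\pm$. So $\HH$ has an orthonormal basis of joint eigenvectors. Let $\chi$ be a joint eigenvector, and pair \eqref{exp} with a vector of finite energy not orthogonal to $\chi$. By Proposition \ref{prop: chiral},
\begin{equation}\label{lead}
Q(x)=\EE(x)\big(1+O(|x|^{-1/2})\big),\qquad x\to\infty\text{ in }\Sigma.
\end{equation}
In particular $Q\not\equiv0$. By Proposition \ref{prop: alg}, $\chi$ is then an eigenvector of $\TT(x)$, and part $(i)$ of Theorem \ref{thm: main} follows. For $\mu>0$ the eigenvalues on $\sS\chi$ are $\varsigma Q(s/x)$ and $T(s/x)$, so statements at $\infty$ imply their analogues at $0$.

Let $\tilde w(x)\coloneqq2\sin(\pi\xi/2)\,w(-x)$. For $0<\arg x<\pi$ this equals $w(q^2x)-w(x)$. We normalize the eigenvalues by
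\[ f(x)\coloneqq g^{-1/2}Q(x)e^{-w(x)-w(s/x)},\qquad t(x)\coloneqq T(x)e^{-\tilde w(x)-\tilde w(s/x)}. \]

\begin{lemma}\label{lem: ft}
Let $\mu\ge0$. Then $|f|\le g^{-1/2}$ on $\Sigma$ and $|t|\le2$ on $-\Sigma$, and $t=1+O(|x|^{-1/2})$ as $x\to\infty$ in $-\Sigma$. For $0<\delta\le\arg x\le\pi(1-g)$,
\begin{equation}\label{ft}
t(x)f(x)=f(q^2x)+O\big(e^{-c|w(x)|-c|w(s/x)|}\big),
\end{equation}
with constants depending only on $g$ and $\delta$.
\end{lemma}
\begin{proof}
By \eqref{unit} and reality, $|Q|\le1$ on the boundary of $\Sigma$. By \eqref{lead}, $f$ is bounded on $\Sigma$, and so it is bounded by $g^{-1/2}$. The complement of $\Sigma$ has opening less than $\pi$ and $Q$ has order less than $1$, so $|Q|\le1$ there by Phragm\'en--Lindel\"of.

For fixed $|x|$, the real part of $w(x)+w(s/x)$ increases strictly with $|\arg x|\in(0,\pi]$, and it is positive inside $\Sigma$. For $x$ in the stated range, $q^2x$ lies inside $\Sigma$ and is further from the positive axis than $q^{-2}x$. So the last term of \eqref{TQ} gives the error in \eqref{ft}.

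By \eqref{ft} and \eqref{lead}, the asymptotics of $t$ hold for $\pi g\le|\arg x|\le\pi(1-g)$. They extend to $|\arg x|\le\pi g$ by Phragm\'en--Lindel\"of. So $t$ is bounded on $-\Sigma$, and by \eqref{unit} it is bounded by $2$.
\end{proof}

We can now prove part $(iii)$ of Theorem \ref{thm: main}. There are no large zeros of $Q$ in $\Sigma$. For large $x$ outside $\Sigma$ we have $T(x)\ne0$ and
\[ T(x)Q(x)=\EE(q^2x)(1+o(1))+\EE(q^{-2}x)(1+o(1)), \]
where $\EE(q^{-2}x)/\EE(q^2x)=e^{icx^\rho}$. By Rouch\'e's theorem there is exactly one zero near each large positive solution of $e^{icx^\rho}=-1$, and there are no others. These zeros are real because $Q$ is real.

\subsection{An estimate uniform in the state}
The eigenvectors at $\mu>0$ do not have finite energy. To apply Proposition \ref{prop: chiral} to them we need a bound valid at all levels.

\begin{lemma}\label{lem: mellin}
Let $\Sigma_0$ be an inner sector. There is a constant $c$ such that every joint eigenvalue $1+F(x)$ of the operators $\ff(x)$ obeys
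\[ \sup_{x\in\Sigma_0}|w(x)F(x)|\le c+c\int_0^\infty\big(|F(qr)|^2+|F(q^3r)|^2\big)r^{\rho-1}dr. \]
\end{lemma}
\begin{proof}
We use Lemma \ref{lem: ft} with $\mu=0$. Write $f=1+F$ and $t=1+G$. By \eqref{ft},
\[ e(r)\coloneqq G(qr)+F(qr)-F(q^3r)=-G(qr)F(qr)+O(e^{-cr^\rho}). \]
Since $|G|\le3$, this gives $|G(qr)|\le4|F(qr)|+|F(q^3r)|+O(e^{-cr^\rho})$. Hence
\[ |e(r)|\le c\big(|F(qr)|^2+|F(q^3r)|^2\big)+O(e^{-cr^\rho}), \]
with constants independent of the eigenvalue.

For real $k\in(0,\frac12)$ let $\hat F$, $\hat G$ and $\hat e$ be the integrals of $F(-r)$, $G(r)$ and $e(r)$ against $r^{k-1}dr$. The functions $F$ and $G$ are bounded and $O(|x|^{-1/2})$ in their sectors, so we may rotate the contours. This gives
\[ \hat G+\big(e^{i\pi k}-e^{i\pi(1-2g)k}\big)\hat F=e^{i\pi gk}\hat e . \]
Both $\hat F$ and $\hat G$ are real, so $2\cos(\pi(1-g)k)\sin(\pi gk)\hat F=\im(e^{i\pi gk}\hat e)$. By Mellin inversion,
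\[ F(-r)=\im\int_0^\infty\Psi(r/r')e(r')\frac{dr'}{r'},\qquad\Psi(z)\coloneqq\frac1{2\pi i}\int_{\re k=1/4}\frac{e^{i\pi gk}z^{-k}\,dk}{2\cos(\pi(1-g)k)\sin(\pi gk)}. \]
The integral for $\Psi$ converges when $|\arg z|<\pi(1-g)$. The first pole to the right of its contour is a simple pole at $k=\rho$. So $|\Psi(z)|\le c|z|^{-\rho}$ for $-z\in\Sigma_0$. The formula for $F$ continues analytically to $\Sigma_0$, where it gives $|x|^\rho|F(x)|\le c\int|e(r)|r^{\rho-1}dr$.
\end{proof}

Call $\chi\in\F\ox\bar\F$ \emph{regular} if $\|(\ff(x)-1)\chi\|=O(|x|^{-1/2})$ on $\Sigma$. Since $\rho<1$, this norm is then square integrable against $r^{\rho-1}dr$ along rays. Let $\phi$ and $\chi$ be regular, and expand both in an orthonormal eigenbasis of $\ff$ and $L_0$. By Lemma \ref{lem: mellin} and the Cauchy--Schwarz inequality, the terms of $w\langle\phi,(\ff-1)\chi\rangle$ have a summable majorant on $\Sigma_0$. So Proposition \ref{prop: chiral} gives
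\begin{equation}\label{reg}
w\,\langle\phi,(\ff-1)\chi\rangle\longrightarrow-\gamma\big\langle\phi,(L_0-\tfrac1{24})\chi\big\rangle,\qquad x\to\infty\text{ in }\Sigma_0,
\end{equation}
where the right hand side is an absolutely convergent sum.

\subsection{Energy and momentum}
We now prove part $(ii)$ of Theorem \ref{thm: main}. Let $\chi$ be a joint eigenvector of $\QQ(x)$, $\sP_\pm$ and $\sC$. It is regular by \eqref{exp} and \eqref{lead}, and hence so are the vectors $\bar X_\ep\chi$. Choose $\psi\in\HH$ of definite charge with
\[ \langle\psi,\chi\rangle=1,\qquad L_0\psi=\ell\psi,\qquad\ff\psi=f_1\psi . \]
Let $\Pi_{\ell'}$ be the spectral projections of $L_0$, and put
\[ \phi_\ep\coloneqq\sum_{\ell'\ne\ell}\frac{\Pi_{\ell'}V_{-\ep}(0)\psi}{\ell-\ell'} . \]
The sum converges because the $V_{\ep,m}$ are uniformly bounded. By \eqref{Ly}, for every vector $\chi'$,
\[ \langle\psi,\yy_\ep(1-\Pi_\ell)\chi'\rangle=\langle\phi_\ep,(f_1-\ff)\chi'\rangle . \]
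Since $\|\yy_\ep\|=O(|x|^{-1/2})$ and $\ff$ is normal, this shows that $\phi_\ep$ is regular. Now take $\chi'=\bar X_\ep\chi$. We apply \eqref{reg}, and use Proposition \ref{prop: chiral} for the term containing $\Pi_\ell$. The result is
\[ w\,\langle\psi,\yy_\ep\bar X_\ep\chi\rangle\longrightarrow-\gamma v_\ep,\qquad v_\ep\coloneqq\sum_m\langle\psi,V_{\ep,m}\bar X_\ep\chi\rangle, \]
and the sum converges absolutely. Since $w/x\to0$, \eqref{exp} yields
\[ w\,(Q/\EE-1)\longrightarrow-\gamma\Big(\ell-\frac\mu2(v_++v_-)-\frac1{24}\Big). \]

On the other hand, Proposition \ref{prop: lc} gives
\[ e^{-i\tau(E+P)/2}=e^{-i\tau\ell}\Big(1+\frac{i\mu}2\sum_\ep\langle\psi,X_\ep[0,\tau]\bar X_\ep\chi\rangle+O(\tau^{2-2g})\Big). \]
By absolute convergence the matrix element is $\tau v_\ep+o(\tau)$. Comparing the terms of order $\tau$, we find $\frac12(E+P)=\ell-\frac\mu2(v_++v_-)$. This proves the first expansion in $(ii)$, and the second is the first one for $\sS\chi$. The proof of Theorem \ref{thm: main} is complete. \qed

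\section{Large volume and the mass gap}\label{sec: gap}
In this section $\mu>0$. We write $x=\sqrt s\,e^{\theta/\rho}$ and $\zeta=e^\theta$, and put
\[ E_*\coloneqq\frac1{12}-\frac{\pi M^2}2\tan\frac{\pi\xi}2 . \]
By Theorem \ref{thm: main}, as $x\to\infty$ in an inner sector,
\begin{equation}\label{fE}
\log f=-\frac{\gamma\,(E+P-E_*)+o(1)}{2w}.
\end{equation}

\subsection{Two eigenstates with real Bethe roots}
At $\mu=0$, the vectors $|0\rangle\ox|0\rangle$ and $|1\rangle\ox|1\rangle-|{-1}\rangle\ox|{-1}\rangle$ span the lowest eigenspaces of $H$ with $\sC=1$ and $\sC=-1$. They extend to analytic families $\chi_\nu(\mu)$ of eigenvectors, $\nu=0,1$, with eigenvalues $E_\nu$. For small $\mu$ these eigenvalues are simple in their sectors. So $\chi_\nu$ is fixed by $\sS$ and has momentum zero, and $\Omega\chi_\nu$ is an eigenvector of $\QQ(x)$. By analyticity the same holds for all $\mu$. In particular $Q(s/x)=(-1)^\nu Q(x)$.

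\begin{proposition}\label{prop: E01}
As $\mu\to\infty$, $E_\nu=E_*+2\nu M\sin(\pi\xi/2)+O(M^{-k})$ for every $k$.
\end{proposition}
\begin{proof}
Define
\[ \cK(\theta)\coloneqq\tfrac1\pi\partial_\theta\arg(1-q^{-2}e^{\theta/\rho}),\qquad\cS(\theta)\coloneqq g+\tfrac1\pi\arg(1+q^{-2}e^{\theta/\rho}). \]
Then $\cK$ is even and positive, while $\cS$ is odd and $|\cS|<g$. Their Fourier transforms are
\[ \hat\cK(\omega)=\frac{\sinh\pi(1-\rho)\omega}{\sinh\pi\rho\omega},\qquad\widehat{\cS'}(\omega)=-\frac{\sinh\pi\xi\omega}{\sinh\pi\rho\omega}. \]
In particular $\int\cK=1-2g$ and $\cK*\sinh=\sinh$.

Suppose that the zeros of $Q$ are simple, and positive apart from $-\sqrt s$ when $\nu=1$. Let $N(\theta)$ be the odd step function which jumps by $1$ at each positive zero. Let $Z(\theta)$ be the continuous odd branch of $\frac1\pi\arg\big(Q(q^{-2}x)/Q(q^{-2}\sqrt s)\big)$. By Hadamard factorization,
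\begin{equation}\label{ZKN}
Z=\cK*N+\nu\cS .
\end{equation}
By \eqref{TQ}, the value of $Z$ at a positive zero lies in $\ZZ+\frac12(1-\nu)$. We claim that for all $\mu>0$ the zeros are as supposed, and that each value $j\in\ZZ+\frac12(1-\nu)$ is taken at exactly one positive zero $\theta_j$.

The estimate \eqref{lead}, and with it the description of the large zeros, is locally uniform in $\mu\ge0$. As $\mu\to0$, $Q$ tends to a multiple of $x^\nu\A_{g\nu}(x)$ on $\CC^\times$. So for small fixed $r$ and small $\mu$, the zeros with $|x|\ge r$ or $|x|\le s/r$ are positive and simple. By the argument principle there are $2\nu$ others, and for $\nu=1$ these are $\pm\sqrt s$ by symmetry. At fixed $x$, \eqref{ZKN} tends to $\frac1\pi\sum_l\arg(1-q^{-2}x/x_l)+\nu(\frac12-2g)$. So \eqref{voros} gives the claim for small $\mu$.

The set of $\mu>0$ for which the claim holds is open, because simple real zeros of a real function stay simple and real. It is also closed. In a limit the zeros remain real, so $Z$ remains continuous, and zeros with different values of $Z$ cannot merge. This proves the claim.

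Since $\cK*N$ is increasing and $|\cS|<\frac12$, the $\theta_j$ increase with $j$, and $\varrho\coloneqq Z-N$ obeys $|\varrho|\le2$. By \eqref{fE}, as $\theta\to+\infty$,
\begin{equation}\label{Zas}
Z=M\sinh\theta+\mathrm{const}+\frac{\cot(\pi\xi/2)}{\pi M}\big(E_\nu-E_*+o(1)\big)e^{-\theta}.
\end{equation}
So $Z-M\sinh\theta$ is bounded. As $\int\cK<1$, we can solve \eqref{ZKN} for it:
\[ Z=M\sinh\theta+\nu(\cS+\cG*\cS)-\cG*\varrho,\qquad\hat\cG\coloneqq\frac{\hat\cK}{1-\hat\cK}=\frac{\sinh\pi(1-\rho)\omega}{2\cosh\frac{\pi\omega}2\sinh\frac{\pi\xi\omega}2}. \]
This is the real form of the equation of \cite{DdV}. The kernel $\cG$ and all its derivatives are $O(e^{-|\theta|})$. Hence all derivatives of $Z-M\sinh\theta$ are bounded uniformly in $M$. For large $M$, then, $Z'\ge\frac12M\cosh\theta$, and $\varrho$ is a periodic sawtooth function of $Z$ with mean zero. Integrating by parts $k\ge2$ times gives
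\[ |\cG*\varrho(\theta)|\le c\int e^{-|\theta-\theta'|}(M\cosh\theta')^{-k}d\theta'\le cM^{-k}e^{-|\theta|}. \]
The Fourier transform of $(\cS+\cG*\cS)'$ is $-\cosh\frac{\pi\xi\omega}2/\cosh\frac{\pi\omega}2$. Therefore
\[ \cS+\cG*\cS=-\tfrac12+\big(\tfrac2\pi\cos\tfrac{\pi\xi}2+o(1)\big)e^{-\theta}. \]
Comparison with \eqref{Zas} completes the proof.
\end{proof}

\subsection{All other eigenstates}
Theorem \ref{thm: gap} follows from Proposition \ref{prop: E01} and the next statement.

\begin{proposition}
Take any sequence of joint eigenvectors with $\mu\to\infty$ and $E\ne E_0$. Then $\liminf\,(E-E_*)/M\ge2\sin(\pi\xi/2)$.
\end{proposition}
\begin{proof}
We pass to subsequences freely. Let $\Sigma_1\coloneqq\{|\arg(-x)|\le\pi g\}$, and note that $-\Sigma$ is the half-plane $\re\zeta\ge0$. Fix a small $\varepsilon>0$. Let $R\ge1$ be the least number such that
\begin{equation}\label{R}
|f-1|\le\varepsilon\ \text{ on }\Sigma_1\qquad\text{and}\qquad|t-1|\le\varepsilon\ \text{ on }{-\Sigma}
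\end{equation}
for $|\zeta|\ge R$, and such that the same holds with $\varsigma f$ in place of $f$ for $|\zeta|\le1/R$.

\emph{Step 1: $R>1$ for large $M$.} Suppose $R=1$, so that $\varsigma=1$. Fix a small $\delta>0$. If $\varepsilon$ is small enough, the three lines theorem gives $|f-1|\le\frac12$ for $|\arg x|\ge\pi g+\delta$. By \eqref{ft}, $Q$ then has no zeros with $|\arg x|\ge\delta$. For $|\arg x|\le\delta$, its zeros are by \eqref{TQ} the points where
\[ Z(\theta)\coloneqq M\sinh\theta+\frac1{2\pi i}\log\frac{f(q^{-2}x)}{f(q^2x)} \]
lies in $\ZZ+\frac12$. The second term is real on the real axis and has bounded derivative. So for large $M$ the zeros are real and simple, and there is one zero $\theta_j$ for each $j\in\ZZ+\frac12$. Let $N$ be the integer nearest to $Z$. By Hadamard factorization $Z-\cK*N$ is constant, and letting $\theta\to\infty$ shows that it is zero.

Let $Z^0$, $N^0$ and $\theta_j^0$ belong to $\chi_0$. Then $\theta_j-\theta_j^0\to0$ as $|j|\to\infty$. Suppose this difference had a positive maximum $d$, attained at $j$. Then $N(\cdot+d)\ge N^0$, with strict inequality on a set of positive measure. This would give $j=Z(\theta^0_j+d)>Z^0(\theta_j^0)=j$. A negative minimum is excluded in the same way. So $Z=Z^0$. The expansions \eqref{fE} at both ends then give $E=E_0$, contrary to assumption.

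\emph{Step 2: a limit at scale $R$.} Applying $\sS$ if necessary, we may assume that one of the inequalities \eqref{R} is an equality somewhere on $|\zeta|=R$. Rescale $x$ so that this arc becomes $|\zeta|=1$. By Lemma \ref{lem: ft} and Montel's theorem, $f$ and $t$ converge to limits $f_\infty$ and $t_\infty$ inside $\Sigma$ and $-\Sigma$. We have $f_\infty\not\equiv0$, and by \eqref{ft}
\begin{equation}\label{lim}
t_\infty(x)f_\infty(x)=f_\infty(q^2x).
\end{equation}
By \eqref{ft} again, $t$ converges uniformly on the closed arc. On the ray $\arg x=\pi(1-g)$ we have $q^2x=x^*$. So $t_\infty$ extends holomorphically across the boundary rays of $-\Sigma$, with modulus $1$ on them. Being bounded, it obeys $|t_\infty|\le1$.

We claim that $t_\infty\not\equiv1$. Suppose otherwise. Then $f_\infty$ is bounded and periodic in $\log x$, hence constant. Before rescaling, $\log|t|$ is $o(1)$ on the arc $|\zeta|=R$, and it is $O(e^{-cM|\zeta|})$ on the imaginary axis beyond the arc. By the maximum principle, $\big|\log|t|\big|\le o(1)\re(R/\zeta)^{1/2}$ for $|\zeta|\ge R$. So the integral of $\log t\,d\theta$ from the arc to infinity tends to zero along the real axis. By Cauchy's theorem the same holds along the ray $\arg x=\pi(1-g)$.

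Now integrate $\log f\,d\theta$ around $\Sigma_1\cap\{|\zeta|\ge R\}$. By \eqref{ft}, the two rays together contribute that integral of $\log t$, up to sign and $o(1)$. So the mean of $\log f$ on the arc tends to zero, and $f_\infty\equiv1$. This contradicts the equality in \eqref{R}, and proves the claim. Since $t_\infty$ is real and close to $1$ at $\zeta=1$, it follows that $|t_\infty|<1$ inside the half-plane.

\emph{Step 3: the energy.} By \eqref{fE} and \eqref{ft}, at fixed $M$ the function $\zeta\log t$ tends to $-2(E+P-E_*)/M$ along both boundary rays. By Phragm\'en--Lindel\"of it does so in the whole half-plane. Integrating $(1+R^2/\zeta^2)\log t\,d\zeta$ around $\{\re\zeta\ge0,\ |\zeta|\ge R\}$ gives
\begin{equation}\label{carl}
\frac{E+P-E_*}{MR}=-\frac1\pi\int_{-\pi/2}^{\pi/2}\log|t|\Big|_{\zeta=Re^{i\phi}}\cos\phi\,d\phi+o(1).
\end{equation}
By Step 2, the right hand side has a positive limit. The same argument at $\zeta=0$ shows that $(E-P-E_*)/MR$ has a non-negative limit. If $R\to\infty$ then $(E-E_*)/M\to\infty$, and we are done.

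So suppose that $R$ is bounded, and undo the rescaling. By reflection, $t_\infty$ is a rational function of $\zeta$, equal to $1$ at $0$ and $\infty$. Thus
\[ t_\infty=\prod_a\frac{\zeta-\zeta_a}{\zeta+\zeta_a},\qquad\re\zeta_a>0, \]
where the zeros form a non-empty set, closed under conjugation, with an even number of elements counted with multiplicity. Applying \eqref{carl} and its analogue at $0$ to both $t$ and $t_\infty$, we obtain
\[ \lim\frac{E-E_*}M=\frac12\sum_a(\zeta_a+\zeta_a^{-1})\ge\sum_a\cos\arg\zeta_a . \]
A zero with $|\arg x|\le\pi(1-2g)$ contributes at least $\sin(\pi\xi/2)$, and the number of such zeros is even. It remains to show that there is one.

\emph{Step 4: the zeros of $t_\infty$.} By \eqref{ft} and the maximum principle, $f$ converges on all of $0<\arg x<2\pi$, and \eqref{lim} holds for $0<\arg x\le\pi(1-g)$. By \eqref{lim}, any limit of dilates of $f_\infty$ towards $0$ or $\infty$ is bounded and periodic. It is therefore a real constant, which is non-zero by \eqref{R}.

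Suppose that $t_\infty$ has no zeros with $|\arg x|\le\pi(1-2g)$. Choose $\phi$ slightly larger than $\pi(1-2g)$, such that $t_\infty$ has no zeros with $|\arg x|\le\phi$ and $f_\infty$ has none on the ray $\arg x=\phi$. The argument of $t_\infty$ has no net change along this ray. By \eqref{lim} and the argument principle, $f_\infty$ has no zeros with $\phi\le\arg x\le\phi+2\pi g$. Being real, it then has none in $\Sigma_1$. But $t_\infty$ must have a zero $x$ with $\pi(1-2g)<\arg x<\pi(1-g)$, and by \eqref{lim} the point $q^2x\in\Sigma_1$ is a zero of $f_\infty$. This contradiction completes the proof.
\end{proof}

\end{document}
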